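\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,geometry}

\newtheorem{theorem}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{claim}[proposition]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\TT}{\mathbb{T}}
\newcommand{\SSS}{\mathbb{S}^1}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\id}{\operatorname{Id}}
\newcommand{\orb}{\operatorname{Orb}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{A stably ergodic diffeomorphism that is not mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $k\geq2$, we construct real-analytic volume-preserving diffeomorphisms of $\TT^3$, and of all higher-dimensional tori, that are stably ergodic in the $C^1$ topology and cyclically permute $k$ disjoint open sets. Hence stable ergodicity implies neither mixing nor essential accessibility, and it does not pass to powers. On $3$-manifolds with virtually solvable fundamental group, we also determine exactly which smooth partially hyperbolic diffeomorphisms are stably ergodic. For these, a finite cyclic factor is the only obstruction to mixing.
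\end{abstract}

\section{Introduction}\label{sec:intro}

Let $M$ be a closed connected manifold and $m$ a probability measure on $M$ with a positive $C^\infty$ density. A diffeomorphism is \emph{conservative} if it preserves $m$. We call a conservative $C^2$ diffeomorphism \emph{stably ergodic} if it has a $C^1$-neighborhood in which every conservative $C^2$ diffeomorphism is ergodic. This implies stable ergodicity in every $C^r$ topology, $r\geq2$. Conservative Anosov diffeomorphisms are stably ergodic \cite{An}. The first non-hyperbolic example, due to Grayson, Pugh and Shub \cite{GPS}, is the time-one map of the geodesic flow of a hyperbolic surface. The theory that grew from it is surveyed in \cite{BPSW,PS}.

For partially hyperbolic systems, the usual route to stable ergodicity is accessibility. The \emph{accessibility class} $AC_f(x)$ consists of the points that can be joined to $x$ by an \emph{$su$-path}, that is, by finitely many arcs of strong stable and strong unstable leaves. The map $f$ is \emph{accessible} if there is only one class, and \emph{essentially accessible} if every measurable union of classes has measure $0$ or $1$. Burns and Wilkinson \cite{BW} proved that, under center bunching, essential accessibility implies the Kolmogorov property, and hence mixing. The toral automorphisms treated by F.~Rodriguez Hertz \cite{RH} and by Argentieri and Ulliana \cite{AU}, whose ergodicity is stable in a higher topology, are not accessible. They are still essentially accessible and mixing.

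This leads to a basic question: \emph{does stable ergodicity imply mixing?} The answer is yes for time-one maps of three-dimensional Anosov flows, by Burns, Pugh and Wilkinson \cite{BPW}, and for affine diffeomorphisms, by Starkov's appendix to \cite{PS}. Avila, Crovisier and Wilkinson \cite{ACW} showed that mixing holds on a $C^1$-open and dense set of conservative partially hyperbolic $C^2$ diffeomorphisms. To our knowledge, the question has remained open in general, even for partially hyperbolic diffeomorphisms of $\TT^3$.

The topological version of the question was asked by Abdenur and Crovisier \cite{AC}. Cheng, Gan and Shi \cite{CGS} answered it with a robustly transitive diffeomorphism of $\TT^3$ that is not topologically mixing. They cut $\TT^3$ along two invariant tori, as in Kan's example \cite{K}, let the map exchange the two halves, and control all perturbations through a few invariant circles with prescribed dynamics. A perturbation is then transitive whether or not the tori survive. Their maps have two singular physical measures with intermingled basins, and are not conservative.

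In this paper we use their idea to show that stable ergodicity does not imply mixing. Accessibility takes the place of their blenders. Ergodic conservative maps that cyclically permute the regions between several tori are already provided by Hammerlindl \cite[Section~2]{H}, so the issue is stability. A perturbation might split a torus into two, and the thin layer between them would destroy ergodicity. We show that one hyperbolic periodic point on each torus prevents this, and that in dimension three such points are also necessary.

Let $f$ be partially hyperbolic with one-dimensional center. An accessibility class that is not open is an immersed hypersurface (Proposition~\ref{prop:gamma}), and we call it an \emph{$su$-leaf}. The union of all $su$-leaves is denoted by $\Gamma(f)$.

\begin{definition}\label{def:cyclic}
A partially hyperbolic diffeomorphism $f$ with one-dimensional center is a \emph{cyclic system of period $k\geq1$} if the following hold.
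\begin{itemize}
\item[(C1)] $\Gamma(f)$ is a finite, possibly empty, union of compact $su$-leaves.
\item[(C2)] Each of these leaves contains a hyperbolic periodic point of $f$.
\item[(C3)] $M\setminus\Gamma(f)$ has $k$ connected components, and $f$ permutes them transitively.
\end{itemize}
\end{definition}

We write $\SSS=\mathbb{R}/\ZZ$. In the examples, $m$ is the Haar measure.

\begin{theorem}\label{thm:main}
Let $A$ be a hyperbolic automorphism of $\TT^d$, $d\geq2$, and let $R$ be a rotation of $\SSS$ of order $k\geq2$. There is a real-analytic arc $\{F_t\}_{t\in[0,t_0]}$ of conservative, partially hyperbolic, real-analytic diffeomorphisms of $\TT^d\times\SSS$ such that
\begin{enumerate}
\item $F_0=A\times R$;
\item for every $t\in(0,t_0]$, $F_t$ is stably ergodic, but $F_t^k$ is not ergodic, and $F_t$ is not weakly mixing, not topologically mixing and not essentially accessible.
\end{enumerate}
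Moreover, each $F_t$ with $t>0$ has a $C^1$-neighborhood in which every conservative $C^2$ diffeomorphism $g$ satisfies the following dichotomy:
\begin{itemize}
\item either $g$ is accessible and has the Kolmogorov property,
\item or $g$ has exactly $k$ $su$-leaves, which are tori, and the $k$ components of their complement are permuted cyclically by $g$ and are the ergodic components of $g^k$.
\end{itemize}
\end{theorem}

\begin{remark}
The failure of mixing cannot itself be stable here, since accessibility is open and dense when the center is one-dimensional \cite{D,HHU}.
\end{remark}

The maps $F_t$ are given by a short formula, and Proposition~\ref{prop:example} shows that they are cyclic systems. The dichotomy is Proposition~\ref{prop:dichotomy}. Stable ergodicity comes from the following criterion, which holds on any manifold and needs no center foliation.

\begin{theorem}\label{thm:criterion}
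Every conservative $C^2$ cyclic system $f$ is stably ergodic. More precisely, let $k$ be its period, and let $g$ be a conservative $C^2$ diffeomorphism sufficiently $C^1$-close to $f$. Then there is a divisor $k'$ of $k$ such that $g^{k'}$ has $k'$ ergodic components, $g$ permutes them transitively, and $g^{k'}$ has the Kolmogorov property on each of them.
\end{theorem}

In dimension three the criterion has a converse. There, Hammerlindl \cite{H} described the possible ergodic decompositions, and Feng \cite{F} recently proved that transitivity and ergodicity are equivalent for conservative partially hyperbolic diffeomorphisms. The next theorem says which of the ergodic ones are stably ergodic.

\begin{theorem}\label{thm:dim3}
Let $f$ be a conservative $C^\infty$ partially hyperbolic diffeomorphism of a closed $3$-manifold with virtually solvable fundamental group. Then $f$ is stably ergodic if and only if it is transitive and every compact $su$-leaf contains a hyperbolic periodic point.
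\end{theorem}

\begin{corollary*}
Let $f$ be as in Theorem~\ref{thm:dim3}, and stably ergodic. Then for some $k\geq1$, $f^k$ has $k$ ergodic components and has the Kolmogorov property on each. If all powers of $f$ are ergodic, then every conservative $C^2$ diffeomorphism $C^1$-close to $f$ has the Kolmogorov property.
\end{corollary*}

\begin{remark}
By recent work of Fenley and Potrie (see \cite[Section~2.3]{LXZ}), $f$ is accessible whenever the fundamental group is not virtually solvable. With their result, which our proofs do not use, Theorem~\ref{thm:dim3} and its corollary hold on every closed $3$-manifold. In higher dimensions, we do not know whether a stably ergodic diffeomorphism all of whose powers are ergodic must be mixing.
\end{remark}

\noindent\emph{Outline of the paper}: Section~\ref{sec:pre} collects the known results that we use. The examples are built in Section~\ref{sec:construction}. Section~\ref{sec:proofs} begins with a list of their properties, and then proves Theorem~\ref{thm:criterion}, Theorem~\ref{thm:main} and Theorem~\ref{thm:dim3}, in this order.

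\section{Preliminaries}\label{sec:pre}

We first recall how accessibility classes behave under perturbation and how they control invariant sets. Then we recall what is known about non-accessible conservative systems.

\subsection{Accessibility classes and ergodicity}

A diffeomorphism $f$ is \emph{partially hyperbolic} if there are a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into nonzero bundles and a Riemannian metric such that
\[
\|Df v^s\|<\min\{1,\|Df v^c\|\}\leq\max\{1,\|Df v^c\|\}<\|Df v^u\|
\]
for every $x\in M$ and all unit vectors $v^\sigma\in E^\sigma(x)$. \emph{Throughout the paper, $\dim E^c=1$.}

The strong leaves, tangent to $E^s$ and $E^u$, are denoted by $W^{ss}(x)$ and $W^{uu}(x)$. We keep the notation $W^s(P)$ for the stable manifold of a hyperbolic periodic point $P$, and write $P_g$ for the continuation of $P$. A set is \emph{$su$-saturated} if it is a union of accessibility classes. If $f$ is $C^2$, the strong foliations are absolutely continuous \cite{BP}.

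Compact pieces of strong leaves depend continuously on the point and on the diffeomorphism \cite{HPS}. Induction on the number of arcs in a path gives the following.

\begin{lemma}\label{lem:paths}
Let $y\in AC_f(x)$ and let $V$ be a neighborhood of $y$. There are a neighborhood $V'$ of $x$ and a $C^1$-neighborhood $\mathcal U$ of $f$ such that $AC_g(x')\cap V\neq\varnothing$ for all $x'\in V'$ and $g\in\mathcal U$.
\end{lemma}

\begin{proposition}\label{prop:gamma}
Let $f$ be partially hyperbolic.
\begin{itemize}
\item[(1)] {\rm(\cite[Proposition~A.3]{HHU})} The set $\Gamma(f)$ is compact and invariant. The $su$-leaves are $C^1$ immersed hypersurfaces tangent to $E^s\oplus E^u$, and they form a lamination of $\Gamma(f)$.
\item[(2)] {\rm(\cite{BHHTU}, following \cite{D})} The map $\Gamma$ is upper semicontinuous: if an open set contains $\Gamma(f)$, then it contains $\Gamma(g)$ for every $g$ sufficiently $C^1$-close to $f$.
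\end{itemize}
\end{proposition}

A connected set disjoint from $\Gamma(f)$ is covered by disjoint open classes, so it lies in a single class. In particular, the open classes are exactly the components of $M\setminus\Gamma(f)$.

A measurable set is \emph{bi-essentially saturated} if it agrees, up to null sets, with a union of strong stable leaves and also with a union of strong unstable leaves. The center bunching condition of \cite{BW} is automatic when $\dim E^c=1$, so we have the following.

\begin{proposition}[\cite{BP}; {\cite[Theorem~5.1]{BW}}]\label{prop:BW}
Let $f$ be a conservative $C^2$ partially hyperbolic diffeomorphism. Every set in the Pinsker algebra of $f$ is bi-essentially saturated. The set of Lebesgue density points of a bi-essentially saturated set is $su$-saturated.
\end{proposition}

\begin{lemma}\label{lem:ergodic}
Let $f$ be as in Proposition~\ref{prop:BW}. Suppose that $f$ transitively permutes $k$ distinct open classes $U_1,\dots,U_k$ whose union has full measure. Then $f$ is ergodic, the $U_j$ are the ergodic components of $f^k$, and $f^k|_{U_j}$ has the Kolmogorov property.
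\end{lemma}

\begin{proof}
Let $B$ belong to the Pinsker algebra and satisfy $m(B\cap U_j)>0$. Then $U_j$ contains a density point of $B$. So all points of $U_j$ are density points of $B$, and $m(U_j\setminus B)=0$. Hence every set in the Pinsker algebra of $f$ is, up to a null set, a union of some of the $U_j$. This algebra is also the Pinsker algebra of $f^k$, and it contains all $f^k$-invariant sets. The three assertions follow.
\end{proof}

\subsection{Non-accessible conservative systems}

Consider the following alternatives for a partially hyperbolic diffeomorphism $f$.
\begin{itemize}
\item[(H1)] $f$ is accessible.
\item[(H2)] $f$ is dynamically coherent, $E^s\oplus E^u$ is integrable, and $f$ is topologically conjugate to a map $(v,\theta)\mapsto(Av,\theta+\alpha)$. Here $A$ is a hyperbolic toral automorphism, and the map acts on the mapping torus of an automorphism commuting with $A$.
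\item[(H3)] There are a continuous surjection $\pi:M\to\SSS$ and a nonempty open set $J\subsetneq\SSS$ such that $\pi^{-1}(I)$ is an accessibility class for every component $I$ of $J$, and $\pi^{-1}(\theta)$ is a periodic $su$-leaf homeomorphic to a torus for every $\theta\notin J$.
\end{itemize}
Under (H2), no periodic point is isolated among the points of the same period. So a map with a hyperbolic periodic point does not satisfy (H2).

\begin{proposition}[{\cite[Theorems~2.2, 3.3, 3.4, 5.1, 5.2]{H}}; \cite{GS}]\label{prop:H}
Let $f$ be a conservative $C^2$ partially hyperbolic diffeomorphism.
\begin{itemize}
\item[(1)] If $f$ is sufficiently $C^1$-close to the product of a hyperbolic toral automorphism and a rotation of $\SSS$, then it satisfies one of {\rm(H1)--(H3)}.
\item[(2)] If $M$ is a $3$-manifold with virtually solvable fundamental group, then some iterate of $f$ has a lift to a finite cover that is Anosov or satisfies one of {\rm(H1)--(H3)}.
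\end{itemize}
\end{proposition}

In \cite{H}, the additional case in (2) is that $E^s\oplus E^u$ is integrable and the lift is topologically conjugate to a hyperbolic automorphism of $\TT^3$. Gan and Shi \cite{GS} proved that such a map is Anosov.

The following regularity results are needed only for Theorem~\ref{thm:dim3}.

\begin{proposition}\label{prop:reg}
Let $f$ be a $C^\infty$ partially hyperbolic diffeomorphism.
\begin{itemize}
\item[(1)] {\rm(\cite{J})} A function that is uniformly $C^\infty$ along two complementary transverse continuous foliations with uniformly $C^\infty$ leaves is $C^\infty$.
\item[(2)] The $su$-leaves form a $C^1$ lamination {\rm(\cite[Theorem~2.10]{H})}. They are uniformly $C^\infty$ submanifolds {\rm(}a consequence of {\rm(1)}, see {\rm\cite[Lemma~4.1]{KS})}.
\item[(3)] {\rm(\cite{HPS,PSW}; see also \cite[Section~2.3]{LXZ})} Suppose that $f$ is dynamically coherent and $\sup_{n\in\ZZ}\|Df^n|_{E^c}\|<\infty$, so that $f$ is $r$-bunched for every $r$. Then the center leaves, and the local strong stable and strong unstable holonomies between them, are uniformly $C^\infty$.
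\end{itemize}
\end{proposition}

\section{Construction of the example}\label{sec:construction}

Let $A$, $R$ and $k$ be as in Theorem~\ref{thm:main}. We use coordinates $(x,\theta)=(x_1,\dots,x_d,\theta)$, write $\partial_1=\partial/\partial x_1$, and put $\bar x=\{x\}\times\SSS$. For $j\in\ZZ/k\ZZ$, let
\[
T_j=\TT^d\times\Big\{\frac jk\Big\},\qquad U_j=\TT^d\times\Big(\frac jk,\frac{j+1}k\Big).
\]

As in \cite{CGS}, we prescribe different dynamics on different periodic fibers. Let $p=0$, and let $q\neq p$ be a periodic point of $A$. The fiber $\bar p$ will carry the hyperbolic points required by (C2). The fiber $\bar q$ will exclude all $su$-leaves other than the $T_j$.

Trigonometric polynomials realize arbitrary $1$-jets on a finite set. So we can choose trigonometric polynomials $a,b:\TT^d\to\mathbb R$ that vanish on $\{p\}\cup\orb(q)$ and satisfy
\[
(\partial_1a,\partial_1b)=(1,0)\ \text{ at }p,\qquad(\partial_1a,\partial_1b)=(0,1)\ \text{ on }\orb(q).
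\]
Define
\begin{equation}\label{eq:H}
H(x,\theta)=a(x)\sin(2\pi k\theta)+b(x)\sin^2(\pi k\theta),\qquad
\mathcal Z=(\partial_1H)\,\partial_\theta-(\partial_\theta H)\,\partial_1 .
\end{equation}
The vector field $\mathcal Z$ is real-analytic and divergence free. Let $\mathcal Z_t$ be its flow, and set
\begin{equation}\label{eq:F}
F_t=(A\times R)\circ\mathcal Z_t .
\end{equation}

Since $H$ vanishes on $T_j$, the field $\mathcal Z$ is tangent to $T_j$. Hence $F_t$ permutes the tori $T_j$, and also the sets $U_j$, in the same way as $A\times R$ does. Both permutations are cycles of length $k$. On the distinguished fibers we have
\begin{equation}\label{eq:fibers}
\mathcal Z=\sin(2\pi k\theta)\,\partial_\theta\ \text{ on }\bar p,\qquad
\mathcal Z=\sin^2(\pi k\theta)\,\partial_\theta\ \text{ on }\orb(q)\times\SSS .
\end{equation}
These two sets are therefore invariant, and on them $\mathcal Z_t$ commutes with $A\times R$.

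\begin{proposition}\label{prop:example}
For every sufficiently small $t>0$, $F_t$ is a cyclic system of period $k$, with $\Gamma(F_t)=\bigcup_jT_j$.
\end{proposition}

\begin{proof}
For small $t$, the map $F_t$ is partially hyperbolic, with bundles and rates close to those of $F_0$. In particular $E^s\oplus E^u$ is transverse to the fibers $\bar x$, and the rates along $E^c$ are close to $1$.

The restriction of $F_t$ to $\bigcup_jT_j$ is $C^1$-close to that of $F_0$. So it is Anosov, with rates close to those of $A$. Comparing rates and dimensions, we see that its stable and unstable manifolds are strong leaves of $F_t$. By local product structure, each $T_j$ is a single accessibility class. Thus $T_j$ is a compact $su$-leaf.

The points $P_j=(p,j/k)\in T_j$ form an orbit of period $k$. By \eqref{eq:fibers}, $DF_t^k(P_j)$ multiplies $\partial_\theta$ by $e^{2\pi k^2t}>1$. Its other eigenvalues are those along $T_j$, so $P_j$ is hyperbolic.

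It remains to exclude other $su$-leaves. The map $F_t$ is not accessible and has a hyperbolic periodic point. By Proposition~\ref{prop:H}(1) it satisfies (H3), so every $su$-leaf $S$ is compact and periodic. As $S$ is transverse to the fibers, the projection $S\to\TT^d$ is a finite covering. Hence $S\cap\bar q$ is finite and nonempty. It is invariant under a power of $F_t$, so it consists of periodic points.

If $n>0$ is a multiple of $k$ and of the period of $q$, then $F_t^n=\mathcal Z_{nt}$ on $\bar q$. By \eqref{eq:fibers}, the only fixed points of this circle map are the points $(q,j/k)$. So $S$ meets some $T_j$, and therefore $S=T_j$.
\end{proof}

\begin{remark}
For $k=2$ there is an even simpler example, which starts from the same map $A\times(-\id)$ as the arc of \cite{CGS}. In \eqref{eq:H} and \eqref{eq:F}, take
\[
A=\begin{pmatrix}2&1\\1&1\end{pmatrix},\qquad R=-\id,\qquad H=\sin(2\pi x_1)\sin(2\pi\theta).
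\]
Then $F_t$ preserves the tori $\theta=0$ and $\theta=\frac12$, and exchanges the two halves of $\TT^3$. For $t>0$, the only periodic points on $\bar p$ are $(p,0)$ and $(p,\frac12)$, and for small $t>0$ both are hyperbolic. The proof above applies to $F_t^2$, with $\bar p$ playing both roles, and shows that there is no other $su$-leaf. So $F_t$ is a cyclic system of period $2$.
\end{remark}

\section{Proof of the theorems}\label{sec:proofs}

Fix a small $t_0>0$. For $t\in(0,t_0]$, we will use only the following properties of $F_t$.
\begin{enumerate}
\item $F_t$ is conservative, and Proposition~\ref{prop:H}(1) applies to all conservative $C^2$ diffeomorphisms $C^1$-close to it.
\item $F_t$ is a cyclic system of period $k$. Its $su$-leaves are the $T_j$ and its open classes are the $U_j$.
\item The hyperbolic points $P_j\in T_j$ form a single orbit.
\end{enumerate}

\subsection{Stable ergodicity}

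In this subsection $f$ is any conservative $C^2$ cyclic system of period $k$. Let $S_1,\dots,S_l$ be its $su$-leaves, and let $P_i\in S_i$ be hyperbolic periodic points. Label the open classes $U_j$, $j\in\ZZ/k\ZZ$, so that $f(U_j)=U_{j+1}$, and choose points $y_j\in U_j$. For $g$ close to $f$, define
\[
U_{j,g}=AC_g(y_j),\qquad \Lambda_g=M\setminus\bigcup_jU_{j,g}.
\]
The classes $U_{j,g}$ need not be distinct.

\begin{proposition}\label{prop:key}
For every conservative $C^2$ diffeomorphism $g$ sufficiently $C^1$-close to $f$:
\begin{itemize}
\item[(1)] the classes $U_{j,g}$ are open, and $g(U_{j,g})=U_{j+1,g}$;
\item[(2)] every accessibility class of $g$ in $\Lambda_g$ contains one of the points $P_{i,g}$;
\item[(3)] $m(\Lambda_g)=0$.
\end{itemize}
\end{proposition}

\begin{proof}
We will shrink the neighborhood of $f$ finitely many times.

Let $C\subset U_j$ be compact. Then $C\cup\{y_j\}$ lies in a compact connected subset of $U_j$. By Proposition~\ref{prop:gamma}(2), this subset is disjoint from $\Gamma(g)$ for $g$ close to $f$. Hence $U_{j,g}$ is open and contains $C$. Applying this to a compact neighborhood of $f(y_j)$ in $U_{j+1}$ gives $g(y_j)\in U_{j+1,g}$, which proves (1).

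It follows that $\Lambda_g$ is compact, $g$-invariant and $su$-saturated for $g$. The same argument shows that
\begin{equation}\label{eq:thin}
\text{any given neighborhood of $\Gamma(f)$ contains $\Lambda_g$ when $g$ is close enough to $f$.}
\end{equation}
The main step is to describe $\Lambda_g$ near the periodic points.

\begin{claim}\label{claim:local}
Each $P=P_i$ has an open neighborhood $V_i$ with the following property. For $g$ close enough to $f$, the set $\Lambda_g\cap V_i$ is contained in $AC_g(P_g)$ and has measure zero.
\end{claim}

\begin{proof}[Proof of the claim]
Passing to inverses changes neither the accessibility classes nor $\Lambda_g$. So we may assume that the center eigenvalue of $P$ has modulus less than $1$. Let $\tau$ be the period of $P$.

The center manifold theorem \cite[Section~5]{HPS} gives $C^1$ arcs $\gamma_g:[-1,1]\to M$ that depend continuously on $g$, are locally invariant under $g^\tau$, and are tangent to the center direction at $\gamma_g(0)=P_g$. The arc $\gamma_f$ is transverse at $P$ to the compact hypersurface $\Gamma(f)$. After shortening and reparametrizing the arcs, we may assume that $\gamma_f$ meets $\Gamma(f)$ only at $P$, and that
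\[
g^\tau\circ\gamma_g=\gamma_g\circ h_g,\qquad h_g(0)=0,\qquad \lambda_1\leq|h_g'|\leq\lambda_2 .
\]
Here $h_g$ maps $[-1,1]$ into itself, and the constants $0<\lambda_1<\lambda_2<1$ do not depend on $g$. By \eqref{eq:thin} and the continuity of $g\mapsto\gamma_g$, for $g$ close to $f$ we have
\begin{equation}\label{eq:fund}
\gamma_g(s)\notin\Lambda_g\quad\text{whenever }\lambda_1\leq|s|\leq1 .
\end{equation}

Suppose that the compact set $\gamma_g^{-1}(\Lambda_g)$ is nonempty, and let $s$ be an element of it with the largest modulus. By \eqref{eq:fund}, $|s|<\lambda_1$. The image of $h_g$ contains $[-\lambda_1,\lambda_1]$, so $s=h_g(s')$ for some $s'\in[-1,1]$, and $|s'|\geq|s|/\lambda_2$. Since $\Lambda_g$ is invariant, $\gamma_g(s')\in\Lambda_g$. Maximality now forces $s=0$. Thus
\begin{equation}\label{eq:onepoint}
\Lambda_g\cap\gamma_g([-1,1])\subset\{P_g\}.
\end{equation}

The local stable manifold $W^s_{loc}(P_g)$ is tangent to $E^s\oplus E^c$ at $P_g$, so it is a transversal to the strong unstable foliation. Near $P_g$ it is foliated by strong stable leaves, which have codimension one in it. It contains the arc $\gamma_g$ near $P_g$, and this arc is transverse to those leaves at $P_g$. All these objects vary continuously with $g$. Hence there is an open neighborhood $V_i$ of $P$, independent of $g$, such that for every $y\in V_i$ there are points
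\[
y'\in W^{uu}_{loc}(y)\cap W^s_{loc}(P_g),\qquad y''\in W^{ss}_{loc}(y')\cap\gamma_g([-1,1]),
\]
where the leaves are those of $g$.

If $y\in\Lambda_g$, then $y''\in\Lambda_g$ by saturation, and $y''=P_g$ by \eqref{eq:onepoint}. Therefore
\[
\Lambda_g\cap V_i\subset\bigcup_{y'\in W^{ss}_{loc}(P_g)}W^{uu}_{loc}(y').
\]
The right-hand side is contained in $AC_g(P_g)$. It has measure zero, because $W^{ss}_{loc}(P_g)$ is a null subset of the transversal $W^s_{loc}(P_g)$ and the strong unstable foliation of $g$ is absolutely continuous.
\end{proof}

Every point of $\Gamma(f)$ is joined to some $P_i$ by an $su$-path of $f$. By Lemma~\ref{lem:paths} and compactness, $\Gamma(f)$ has a neighborhood $N$ such that, for $g$ close to $f$, the $g$-class of every point of $N$ meets $\bigcup_iV_i$. By \eqref{eq:thin} we may assume that $\Lambda_g\subset N$. So every class in $\Lambda_g$ meets some $\Lambda_g\cap V_i$, and (2) follows from the claim.

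Finally, suppose that $m(\Lambda_g)>0$. Then $\Lambda_g$ contains one of its own density points. By Proposition~\ref{prop:BW}, the whole class of that point consists of density points of $\Lambda_g$. This class meets some $V_i$, so $m(\Lambda_g\cap V_i)>0$. This contradicts the claim, and proves (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
By Proposition~\ref{prop:key}, the open classes $U_{j,g}$ cover a set of full measure and form a single orbit under $g$. Since $g^k(U_{j,g})=U_{j,g}$, the number $k'$ of distinct classes in this orbit divides $k$. Now apply Lemma~\ref{lem:ergodic} to $g$.
\end{proof}

\subsection{Keeping one leaf means keeping the period}

\begin{proposition}\label{prop:dichotomy}
Let $t\in(0,t_0]$, and let $g$ be a conservative $C^2$ diffeomorphism sufficiently $C^1$-close to $F_t$. If $g$ is not accessible, then it has exactly $k$ $su$-leaves, all of them tori, and exactly $k$ open classes, which it permutes transitively.
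\end{proposition}

\begin{proof}
The map $g$ has a hyperbolic periodic point and is not accessible, so it satisfies (H3). Apply Proposition~\ref{prop:key} with $f=F_t$. The null set $\Lambda_g$ contains no open class. Hence $\Gamma(g)=\Lambda_g$, and the open classes of $g$ are the $U_{j,g}$, which are permuted transitively.

Every $su$-leaf of $g$ contains one of the $k$ points $P_{j,g}$. These points form one orbit and $\Gamma(g)\neq\varnothing$, so all of them lie in $\Gamma(g)$. They lie on different leaves, because leaves are connected and $\Gamma(g)$ is contained in a union of small disjoint neighborhoods of the $T_j$. Thus there are exactly $k$ leaves. In the notation of (H3), $\SSS\setminus J$ has $k$ points. So $J$ has $k$ components, and there are $k$ open classes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $t\in(0,t_0]$, the map $F_t$ is stably ergodic by Proposition~\ref{prop:example} and Theorem~\ref{thm:criterion}. The open set $U_0$ is $su$-saturated, is invariant under $F_t^k$, and has measure $1/k$. Moreover, $F_t^n(U_0)\cap U_0=\varnothing$ unless $k$ divides $n$. So $F_t^k$ is not ergodic, and $F_t$ is not weakly mixing, not topologically mixing and not essentially accessible. The dichotomy follows from Proposition~\ref{prop:dichotomy} and Lemma~\ref{lem:ergodic}.
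\end{proof}

\subsection{A compact leaf without hyperbolic points means instability}

From now on, $f$ and $M$ are as in Theorem~\ref{thm:dim3}. We first restate Proposition~\ref{prop:H}(2) without covers or iterates.

\begin{lemma}\label{lem:cases}
One of the following holds.
\begin{itemize}
\item[(a)] $f$ is accessible or Anosov, and has no compact $su$-leaf.
\item[(b)] $\Gamma(f)\neq\varnothing$, and every $su$-leaf is compact and periodic.
\item[(c)] $\Gamma(f)=M$, every $su$-leaf is compact, and none is periodic. Some iterate of $f$ has a dynamically coherent lift to a finite cover.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\hat f$ be the lift given by Proposition~\ref{prop:H}(2). The accessibility classes of $f$ are the projections of those of $\hat f$. Since the cover is finite, a compact leaf of $\hat f$ is periodic if and only if its projection is.

If $\hat f$ is accessible or Anosov, then so is $f$. In the Anosov case, one of the stable and unstable foliations is one-dimensional, and so is a strong foliation. Its leaves are dense because $f$ is conservative. Hence there is no compact $su$-leaf, and we are in case (a).

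If $\hat f$ satisfies (H3), we are in case (b).

If $\hat f$ satisfies (H2), the coordinate $\theta$ is a continuous factor map onto a rotation, so it is constant on strong leaves. Its level sets are topological $2$-tori. By invariance of domain, each $su$-leaf is open in its level set, so each level set is a single compact leaf. We are in case (b) if $\alpha$ is rational, and in case (c) otherwise.
\end{proof}

\begin{proposition}\label{prop:neutral}
If a periodic compact $su$-leaf $S$ contains no hyperbolic periodic point, then $f$ is a $C^1$-limit of non-ergodic conservative $C^\infty$ diffeomorphisms.
\end{proposition}

\begin{proof}
We will perturb $f$ so that its return map preserves all thin tubes around $S$.

\emph{Step 1: the linear model.} Let $n$ be the least period of $S$. By Proposition~\ref{prop:reg}(2), $S$ is a $C^\infty$ closed surface. The map $f_S=f^n|_S$ is an Anosov diffeomorphism of this surface, so it is transitive.

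Let $L$ be the bundle map over $f_S$ induced by $Df^n$ on the smooth line bundle $\nu=TM|_S/TS$. At periodic points, the multipliers of $L$ are the center eigenvalues, which have modulus $1$ by hypothesis. By the smooth Liv\v{s}ic theorem \cite{LMM}, a $C^\infty$ function with zero sum on every periodic orbit of $f_S$ is the coboundary of a $C^\infty$ function. Applying this to $\log\|L\|$, we get a smooth $L$-invariant metric on $\nu$.

This metric gives local coordinates $(x,z)$ on $\nu$, with $x\in S$ and $z$ defined up to sign, in which $L(x,z)=(f_S(x),\pm z)$. The maps and vector fields on $\nu$ that we construct do not depend on this sign, so $S$ is allowed to be one-sided. Dividing the density of $m$ along $S$ by $|dz|$ gives a smooth $f_S$-invariant measure $\mu$ on $S$. Hence $L$ preserves $\mu\times dz$.

\emph{Step 2: a good chart.} Choose a smooth line field $E$ along $S$ that is $C^0$-close to $E^c$. Let $\Psi$ be a smooth tubular neighborhood map, from a neighborhood of the zero section of $\nu$ into $M$, whose derivative along $S$ sends each normal vector to its representative in $E$. Then $\Psi^*m=\rho(x,z)\,d\mu\,dz$ with $\rho(x,0)=1$. Replacing $z$ by $\int_0^z\rho(x,w)\,dw$ does not change $D\Psi$ along $S$, so we may assume that $\Psi^*m=\mu\times dz$. Along $S$, the norms of $D\Psi$ and of its inverse are bounded independently of $E$.

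The map $\varphi=L^{-1}\circ\Psi^{-1}\circ f^n\circ\Psi$ is defined near $S$, fixes $S$ pointwise, and preserves $\mu\times dz$. Along $S$ we have $D\varphi(\partial_z)=\partial_z+v(x)$, with $v(x)\in T_xS$.

To estimate $v$, write $D\Psi(\partial_z)=e^c+e$ along $S$, with $e^c\in E^c$ and $e\in TS$. The invariance of $E^c$ gives
\[
v(x)=e(x)\mp Df_S^{-1}\big(e(f_S(x))\big).
\]
So, given $\varepsilon>0$, we can choose $E$ such that $\|v\|_{C^0}<\varepsilon$. We fix such an $E$. The constants implicit in $O(\cdot)$ below may depend on it.

\emph{Step 3: cutting off $\varphi$.} Write $\varphi(x,z)=(\varphi^1(x,z),\,z\varphi^2(x,z))$, where $\varphi^1(x,0)=x$ and $\varphi^2(x,0)=1$. For $s\in[0,1]$, put
\[
\varphi_s(x,z)=\big(\varphi^1(x,sz),\,z\varphi^2(x,sz)\big).
\]
On a small neighborhood of $S$, this is a smooth isotopy of embeddings from the identity to $\varphi$, fixing $S$ pointwise. For $s>0$, $\varphi_s$ is the conjugate of $\varphi$ by $(x,z)\mapsto(x,sz)$, so it preserves $\mu\times dz$. Hence the field $X_s=(\partial_s\varphi_s)\circ\varphi_s^{-1}$ is divergence free. It vanishes on $S$, and its component in the $x$-direction is $Y_s=z\,v(x)+O(z^2)$.

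Let
\[
G_s(x,z)=\int_0^zY_s(x,w)\,dw=\tfrac12z^2v(x)+z^3Q_s(x,z),
\]
where $Q_s$ is smooth. Since $X_s$ is divergence free and vanishes on $S$, we have
\[
X_s=\partial_zG_s-(\dv_\mu G_s)\,\partial_z,
\]
where $\dv_\mu$ is the divergence in the variable $x$.

Fix an even smooth function $\chi$, equal to $1$ near $0$ and supported in $(-1,1)$. For small $\delta>0$, put $\chi_\delta(z)=\chi(z/\delta)$ and
\[
X_s^\delta=\partial_z(\chi_\delta G_s)-\chi_\delta\,(\dv_\mu G_s)\,\partial_z .
\]
This field is divergence free, is supported in $\{|z|<\delta\}$, and equals $X_s$ near $S$. The expansion of $G_s$ gives
\[
\|\partial_z^2(\chi_\delta G_s)\|_{C^0}\leq C\varepsilon+O(\delta),
\]
where $C$ depends only on $\chi$. The field $X_s^\delta$ itself, and all its other first derivatives, are $O(\delta)$.

Let $\psi_\delta$ be the time-one map of the time-dependent field $X_s^\delta$. It preserves $\mu\times dz$, is the identity outside $\{|z|<\delta\}$, and equals $\varphi$ near $S$. Extend $\xi_\delta=\Psi\circ\psi_\delta\circ\Psi^{-1}$ to $M$ by the identity. For $\varepsilon\leq1$, Gronwall's inequality and the bound on $D\Psi^{\pm1}$ along $S$ give
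\[
\limsup_{\delta\to0}d_{C^1}(\xi_\delta,\id)\leq C'\varepsilon,
\]
with $C'$ independent of $E$ and $\varepsilon$.

\emph{Step 4: conclusion.} The map $g=f\circ\xi_\delta^{-1}$ is conservative and $C^\infty$. It is arbitrarily $C^1$-close to $f$ if we choose first $\varepsilon$ and then $\delta$ small. For small $\delta$, the support of $\xi_\delta$ is disjoint from $f(S),\dots,f^{n-1}(S)$. So near $S$ we have
\[
g^n=f^n\circ\xi_\delta^{-1}=\Psi\circ L\circ\Psi^{-1}.
\]
Thus every sufficiently thin tube $\Psi(\{|z|<\eta\})$ is $g^n$-invariant. Its $g$-orbit is an invariant set of arbitrarily small positive measure, and $g$ is not ergodic.
\end{proof}

Case (c) is unstable for a more familiar reason: an irrational rotation can be made rational. For the systems of \cite[Theorem~2.2]{H}, this is part of that statement. We give a proof because we need the perturbation on $M$ itself, and not on a cover.

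\begin{proposition}\label{prop:irrational}
In case {\rm(c)} of Lemma~\ref{lem:cases}, $f$ is not stably ergodic.
\end{proposition}

\begin{proof}
The $su$-leaves form a $C^1$ foliation of codimension one with all leaves compact. By Reeb stability, its leaf space is a circle or a closed interval. The endpoints of an interval would be periodic leaves. So the leaves are the fibers of a $C^1$ submersion $\pi:M\to\SSS$.

The measure $\pi_*m$ has a positive continuous density, so we may reparametrize $\SSS$ to make it the Lebesgue measure. Then $f$ induces an isometry of $\SSS$ without periodic points, and $\pi\circ f=\pi+\alpha$ for some $\alpha$. Hence $d\pi\circ Df=d\pi$. As $d\pi$ does not vanish on $E^c$, we get $\sup_{n\in\ZZ}\|Df^n|_{E^c}\|<\infty$.

We claim that the foliation is $C^\infty$. This is a local property, so we check it for the dynamically coherent lift. Consider the local projection along $su$-plaques onto a fixed center arc. It is constant on $su$-plaques. On each nearby center plaque, it is the composition of a strong stable and a strong unstable holonomy. By Proposition~\ref{prop:reg}, it is a $C^\infty$ submersion, which proves the claim. The leaf space thus has a $C^\infty$ structure in which the image of $m$ has a positive $C^\infty$ density. So the normalized map $\pi$ is $C^\infty$.

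Take a smooth vector field $X^0$ with $d\pi(X^0)=1$. For every smooth function $u$ on $\SSS$,
\[
\int(u\circ\pi)\,\dv X^0\,dm=-\int u'\circ\pi\,dm=0 .
\]
So $\dv X^0$ has zero mean on each fiber, with respect to the conditional measure of $m$. Solving the Poisson equation on each fiber, we get a smooth vector field $Y$ tangent to the fibers with $\dv Y=\dv X^0$.

The flow $X_s$ of $X=X^0-Y$ is conservative, and $\pi\circ X_s\circ f=\pi+\alpha+s$. Hence $X_s\circ f$ is not ergodic when $\alpha+s$ is rational, and such $s$ can be arbitrarily small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dim3}]
Suppose that $f$ is stably ergodic. Then it is transitive. Case (c) of Lemma~\ref{lem:cases} is excluded by Proposition~\ref{prop:irrational}, so every compact $su$-leaf is periodic. By Proposition~\ref{prop:neutral}, each one contains a hyperbolic periodic point.

Conversely, suppose that $f$ is transitive and that every compact $su$-leaf contains a hyperbolic periodic point. Then case (c) is again excluded. In case (a), $f$ is Anosov or is a cyclic system with $\Gamma(f)=\varnothing$, so it is stably ergodic by \cite{An} or by Theorem~\ref{thm:criterion}.

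In case (b), we show that $f$ is a cyclic system. Let $S$ be an $su$-leaf and $P\in S$ a hyperbolic periodic point. Replacing $f$ by $f^{-1}$ if needed, assume that the center eigenvalue of $P$ has modulus less than $1$. Then $P$ has a neighborhood $V$ such that every strong unstable leaf through $V$ meets $W^s(P)$. So any $su$-leaf $S'$ that meets $V$ also meets $W^s(P)$. Being compact and periodic, $S'$ contains $P$, and hence $S'=S$.

By Lemma~\ref{lem:paths}, the union of the classes that meet $V$ is a neighborhood of $S$, and we have just seen that it meets no other $su$-leaf. Thus every leaf is open in the compact set $\Gamma(f)$, which gives (C1). Condition (C2) is the hypothesis. The complement of $\Gamma(f)$ now has finitely many components, and transitivity gives (C3). By Theorem~\ref{thm:criterion}, $f$ is stably ergodic.
\end{proof}

\begin{proof}[Proof of the Corollary]
The previous proof shows that $f$ is Anosov or is a cyclic system. Conservative $C^2$ Anosov diffeomorphisms have the Kolmogorov property \cite{An}, and being Anosov is $C^1$-open, so the first case is clear. If $f$ is a cyclic system of period $k$, the first assertion is Lemma~\ref{lem:ergodic}. If in addition $f^k$ is ergodic, then $k=1$, and Theorem~\ref{thm:criterion} gives the second assertion.
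\end{proof}

\end{document}
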